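# Minimal pentagons in the three-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Bobenko, Heller and Schmitt that, for every reflection group of the round three-sphere, each combinatorial type of pentagon in the fundamental domain is realised by a closed embedded minimal surface. The same holds for an infinite class of polygons with arbitrarily many sides. The proof rests on a strict width inequality for a multi-parameter family of polygons and on a nodal domain argument which yields embeddedness.

## 1 Introduction

The classical embedded minimal surfaces in the round sphere $\mathbb S^3$ are assembled from a single piece by reflections. For the surfaces of Lawson [Law] and of Karcher, Pinkall and Sterling [KPS], this piece is a quadrilateral meeting the four faces of a tetrahedron orthogonally. Further examples have been obtained by gluing [Kap, KM], by equivariant min-max theory [Ket], and by the equivariant eigenvalue optimisation of Karpukhin, Kusner, McGrath and Stern [KKMS].

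Bobenko, Heller and Schmitt [BHS] began a systematic study of *minimal reflection surfaces*. These are closed embedded minimal surfaces, other than great spheres, which are invariant under a reflection group and meet its fundamental domain in a disc. They classified the ways to inscribe a pentagon in such a domain and computed examples with loop group methods. They then conjectured that for every reflection group, every type of pentagon is realised by a minimal reflection surface. In this article we prove their conjecture as a special case of a theorem on polygons with any number of sides.

Let $G\subset \mathrm O(4)$ be a finite reflection group of rank $r\in\{3,4\}$. Its fundamental domain $T\subset\mathbb S^3$ has faces $F_1,\dots,F_r$, and $F_i$ meets $F_j$ at an angle $\pi/m_{ij}$. A *word* is a cyclic sequence of letters from $\{1,\dots,r\}$ in which neighbours are different. It is *full* if every letter occurs. We write $w'\preceq w$ if $w'$ is a cyclic subsequence of $w$. A full word is *unmixed with base $b$* if, once all letters $b$ are deleted, the occurrences of each remaining letter are consecutive. This property passes to full subwords.

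**Theorem 1.1.** *Let $G\subset\mathrm O(4)$ be a finite reflection group of rank $3$ or $4$, and let $w=(w_1,\dots,w_p)$ be an unmixed word with base $b$ and length $p\ge4$. Then $\mathbb S^3$ contains a closed, connected, embedded, $G$-invariant minimal surface $\Sigma_w$ with the following properties.*

1. *$\Sigma_w\cap T$ is a disc bounded by $p$ arcs, which lie successively in $F_{w_1},\dots,F_{w_p}$. The genus of $\Sigma_w$ is*
$$1+\frac{|G|}{4}\Big(p-2-\sum_{i=1}^p\frac1{m_{w_iw_{i+1}}}\Big).$$
2. *The area of $\Sigma_w$ is strictly less than $|G|\,\mathscr H^2(F_b)$. It is strictly greater than that of $\Sigma_{w'}$ for every proper full subword $w'$ of length at least four.*
3. *The first nonzero Laplace eigenvalue of $\Sigma_w$ equals $2$.*

**Corollary 1.2.** *For every reflection group of $\mathbb S^3$ and every combinatorial type of pentagon in its fundamental domain, there is a minimal reflection surface of that type.*

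Some cases were known. Certain pentagons are pieces of the surfaces in [Law, KPS, Kap, KM], as noted in [BHS]. The closest earlier result is [KKMS, Theorem 1.1], which produces doublings of the equator for groups of the form $\mathbb Z_2\times G'$. It contains the existence statement of Theorem 1.1 when the face $F_b$ is orthogonal to all the others. No face has this property for the groups in Table 1. For instance, the surfaces of genus $(k-1)l+1$ with $k,l\ge3$ had, to our knowledge, only been obtained numerically.

*Table 1: Genera of the pentagonal surfaces for groups without a factor $\mathbb Z_2$ generated by a reflection.*

| group | rank | order | genera |
|---|---|---|---|
| tetrahedral | 3 | 24 | 6, 8 |
| octahedral | 3 | 48 | 12, 16, 18 |
| icosahedral | 3 | 120 | 30, 40, 48 |
| $\mathbb D_k\times\mathbb D_l$ | 4 | $4kl$ | $(k-1)l+1$, $(k-1)(2l-1)$, and the same with $k,l$ exchanged |
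| 5-cell | 4 | 120 | 21, 26, 31, 36 |
| demitesseract | 4 | 192 | 41, 57 |
| 16-cell | 4 | 384 | 65, 73, 81, 89, 97, 105, 113, 121, 129 |
| 24-cell | 4 | 1152 | 193, 265, 289, 337, 361 |
| 600-cell | 4 | 14400 | 2401, 2881, 3001, 3481, 3601, 4081, 4561, 4681, 5161 |

The picture of a pentagon lying between two quadrilaterals comes from the construction of the genus one critical catenoid by Franz, Ketover and Schulz [FKS]. An octant of their surface is a pentagon of type $(1,2,1,3,4)$, with the boundary sphere playing the role of one face. They find it in a reflection-equivariant two-parameter family joining two critical catenoids. The octants of these catenoids are the two quadrilaterals obtained by shrinking one of the sides labelled $1$. The width of the family strictly exceeds that of its boundary, and the resulting critical point is a true pentagon.

Their control of the limit uses uniqueness theorems for discs and annuli, which have no counterpart for general $G$. Our family is instead the $(p-3)$-dimensional space of conformal polygons with word $w$, whose boundary consists of polygons with shorter words. Following [KKMS], we measure each member by an eigenvalue functional. We show that opening a missing side strictly increases the width, so that the maximum is attained at a polygon with word $w$.

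The maximiser is at first only a branched minimal immersion into a sphere of unknown dimension. For unmixed words, a nodal domain argument in the spirit of Radó shows that it lies in $\mathbb S^3$ and that its fundamental piece is a graph over the base face. For doublings of the equator, such a graphical structure was found in [KKMS].

**Remark 1.3.** The reduction of existence to a strict inequality is standard in eigenvalue optimisation [Pet, KKMS, KPSt]. The inequality itself is not automatic, as there are group actions without any maximising metric [KKMS2].

**Remark 1.4.** We do not prove that $\Sigma_w$ is the only minimal reflection surface with word $w$.

We proceed as follows.

- Section 2 sets up the equivariant eigenvalue problem on a labelled disc.
- Section 3 shows that conformal eigenmaps with unmixed word are embeddings into $\mathbb S^3$.
- Section 4 introduces the families and shows that their width is attained.
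- Section 5 establishes the strict width inequality and completes the proofs.

## 2 Equivariant eigenvalue theory for reflection groups

### 2.1 Reflection groups

Write $\mathbb R^4=\mathbb R^r\oplus\mathbb R^{4-r}$, where $G$ acts trivially on the second summand. Let $n_j\in\mathbb R^r$ be the inward unit normal of $F_j$ and $s_j$ the corresponding reflection. Then $\langle n_i,n_j\rangle\le0$ for $i\ne j$. We use the following facts from [Hum, Chapters 1 and 2].

- Every orbit in $\mathbb S^3$ meets $T$ exactly once. The stabiliser of a vector in the cone over $T$ is generated by those $s_j$ which fix it.
- If $g$ is a product of reflections $s_i$ with $i\neq j$, then $gn_j$ is a nonnegative combination of $n_1,\dots,n_r$.
- $\mathbb R^r$ is an orthogonal sum of nontrivial irreducible representations $R_\alpha$, and each $n_j$ lies in one of them.

### 2.2 Labelled discs

Let $D$ be the open unit disc. A *labelling* $\ell$ divides $\partial D$ by finitely many *vertices* into open arcs, called *sides*, and assigns different letters to adjacent sides. Reading the letters counterclockwise gives a word $w(\ell)$. For $x\in\overline D$, let $G_x$ be generated by those $s_j$ for which $x$ lies in a closed $j$-side.

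If $w(\ell)$ is full, we also call $\ell$ full. In that case, identifying $(g,x)$ with $(g',x)$ whenever $g^{-1}g'\in G_x$ turns $G\times\overline D$ into a closed connected orientable surface $S=S_\ell$. It carries a $G$-invariant conformal structure, defined by reflection across the sides. At a vertex between the letters $i$ and $j$, a local coordinate is the $m_{ij}$-th root of a half-plane coordinate. The stabiliser of $x\in\overline D\subset S$ is $G_x$, so no point is fixed by all of $G$.

Invariant functions on $S$ correspond to functions on $D$. Equivariant maps $S\to\mathbb R^r$ of class $H^1$ correspond to elements of
$$H_\ell=\{v\in H^1(D,\mathbb R^r):\ \langle v,n_j\rangle=0\text{ on every }j\text{-side}\}.$$
This space splits as $\bigoplus_\alpha H_\alpha$, according to the summands $R_\alpha$. If $\ell$ is full, it contains no nonzero constants, so the Poincaré inequality holds on it.

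A *density* is a nonzero function $V\ge0$ belonging to $L^q(D)$ for some $q>1$. We regard $V\,dx$ as an invariant measure on $S$. We call $V$ *regular* if this measure is smooth on $S$ and vanishes at only finitely many points. We set
$$Q_V(v)=\int_D|\nabla v|^2-V|v|^2,\qquad H_V=\Big\{\psi\in H^1(D):\int_DV\psi=0\Big\}.$$

**Definition 2.1.** A density $V$ is *admissible* for $\ell$ if $Q_V\geq0$ on $H_\ell\oplus H_V$. We denote by $\Lambda(\ell)$ the supremum of $\int_DV$ over all admissible densities.

The condition on $H_V$ is equivalent to
$$\min_{c\in\mathbb R}\int_DV(\psi-c)^2\le\int_D|\nabla\psi|^2\quad\text{for all }\psi\in H^1(D).\tag{2.1}$$
It therefore suffices to check $Q_V\ge0$ on any complement of the constants. Admissibility is preserved when $V$ is decreased, and $\Lambda$ is invariant under Möbius transformations of $D$. If $\ell$ is full, small constants are admissible, so $\Lambda(\ell)>0$.

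### 2.3 First eigenfunctions

Let $\ell$ be full and $V$ regular. Let $\lambda_\alpha$ be the minimum of $\int|\nabla v|^2/\int V|v|^2$ on $H_\alpha\setminus\{0\}$. The minimisers extend to smooth equivariant solutions of $-\Delta v=\lambda_\alpha Vv$ on $S$. The second part of the next lemma adapts an argument of Choe and Soret [CS].

**Lemma 2.2.**

1. *The eigenvalue $\lambda_\alpha$ is simple. It has an eigenfunction $u_\alpha$ such that, for every $n_j\in R_\alpha$, we have $\langle u_\alpha,n_j\rangle>0$ on $\overline D$ outside the closed $j$-sides.*
2. *$V$ is admissible if and only if the first nonzero eigenvalue $\lambda_1(S,V)$ of $-\Delta\varphi=\lambda V\varphi$ on $S$ is at least $1$.*

*Proof.* (1) Let $C\subset R_\alpha$ be the cone of vectors having nonnegative product with all $n_j\in R_\alpha$, and let $\Pi$ be the nearest point projection onto $C$. Then $\Pi\xi-\xi=\sum c_in_i$, where $c_i\ge0$, and $c_i=0$ whenever $\langle\Pi\xi,n_i\rangle>0$. Since $\langle n_i,n_j\rangle\le0$ for $i\ne j$, it follows that $\langle\xi,n_j\rangle=0$ implies $\langle\Pi\xi,n_j\rangle=0$.

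Thus $\Pi v$ and $v-\Pi v$ belong to $H_\alpha$ whenever $v$ does. They are pointwise orthogonal. Moreover $\langle\nabla\Pi v,\nabla(v-\Pi v)\rangle\ge0$ almost everywhere, because $\Pi$ is the projection onto a convex set. Hence, if $v$ is a minimiser, then $\Pi v$ is a minimiser or zero.

Suppose $\Pi v\neq0$. Each $\langle\Pi v,n_j\rangle$ with $n_j\in R_\alpha$ is nonnegative and superharmonic in $D$. If it vanished in $D$, it would vanish on $S$ by unique continuation, and irreducibility would give $\Pi v=0$. So $\Pi v$ maps $D$ into the interior of $C$, which forces $v=\Pi v$. As $\Pi v$ and $\Pi(-v)$ cannot both vanish, one of $\pm v$ maps $D$ into the interior of $C$. This proves simplicity, and we call that map $u_\alpha$.

If $x\in\partial D$ is not in a closed $j$-side, then $\langle u_\alpha,n_j\rangle\ge0$ on the neighbourhood $G_x\overline D$ of $x$, by the second fact in Section 2.1. The strong maximum principle gives positivity at $x$.

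(2) The components of equivariant maps to $\mathbb R^r$ have mean zero, so $\lambda_1(S,V)\ge1$ implies admissibility. Conversely, let $V$ be admissible and let $\varphi$ be a first eigenfunction. If $\varphi$ is invariant, then $\lambda_1(S,V)\ge1$ by (2.1). Otherwise some $\varphi-\varphi\circ s_j$ is a nonzero eigenfunction vanishing on the fixed set of $s_j$.

By (1) and the first fact in Section 2.1, the points $x\in S$ and $\sum_\alpha u_\alpha(x)$ have the same stabiliser. So if $n_j\in R_\alpha$, the zero set of $\langle u_\alpha,n_j\rangle$ is exactly the fixed set of $s_j$. Therefore $\lambda_\alpha$ is the lowest Dirichlet eigenvalue on each component of its complement, and $\lambda_1(S,V)\ge\lambda_\alpha\ge1$. ∎

Consider any map
$$u=\sum_\alpha t_\alpha u_\alpha\qquad\text{with all }t_\alpha>0.\tag{2.2}$$
As in the proof, $x$ and $u(x)$ have the same stabiliser for every $x\in S$. Let $\nu$ be the outward normal of $D$. Equivariance and Hopf's lemma give a positive function $c$ such that
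$$\partial_\nu u=-c\,n_j\quad\text{on every }j\text{-side}.\tag{2.3}$$

### 2.4 The conformal maximisation theorem

The following result is our only substantial external input.

**Theorem 2.3** ([KKMS, Theorem 1.12], [Vin, Corollary 1.4]). *Let a finite group act conformally on a closed connected surface $S$, with no point fixed by the whole group. Then there is a nonconstant smooth equivariant harmonic map $\Phi$ from $S$ to a round sphere with $\lambda_1(S,|\nabla\Phi|^2)=1$, such that $\int_S|\nabla\Phi|^2$ is the supremum of $\lambda_1\cdot\mathrm{Area}$ over all invariant metrics in the conformal class.*

**Corollary 2.4.** *If $\ell$ is full, then $\Lambda(\ell)$ is attained by a regular admissible density.*

*Proof.* The differential of a nonconstant harmonic map has isolated zeros. So $|\nabla\Phi|^2$ is regular, and it is admissible by Lemma 2.2.

Any admissible $V$ is a limit in $L^q(D)$, for some $q>1$, of densities $V_i$ which are smooth and positive on $S$. By the Hölder, Sobolev and Poincaré inequalities, $V_i/(1+o(1))$ is admissible. Lemma 2.2 and Theorem 2.3 then give $|G|\int_DV\le\int_S|\nabla\Phi|^2$. ∎

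## 3 Surfaces with unmixed words

In this section $w(\ell)$ is unmixed with base $b$, and $V$ is a regular admissible density with $\lambda_\alpha=1$ for all $\alpha$. We fix $u$ as in (2.2). Let $\mathcal N_0$ be the null space of $Q_V$ on $H_V$. Its elements are the invariant solutions of $-\Delta\psi=V\psi$ on $S$.

**Lemma 3.1.** *Let $a\in\mathbb R^r$ be orthogonal to $n_b$, let $\psi\in\mathcal N_0$, and suppose $(a,\psi)\ne(0,0)$. Then $f=\langle a,u\rangle+\psi$ has the following properties.*

1. *$f$ and $\nabla f$ have no common zero in $D$.*
2. *$f$ does not take alternating signs at four successive points of a $b$-side.*
3. *If $r=3$ and $a=0$, then $f\neq0$ at every vertex between the two letters other than $b$.*

*Proof.* We have $-\Delta f=Vf$, and $\partial_\nu f=-c\langle a,n_j\rangle$ on the $j$-sides by (2.3). In particular $f\not\equiv0$.

A *nodal domain* is a component $\Omega$ of $\{f\ne0\}$ in $\overline D$. It *touches* the letter $j$ if it meets a $j$-side. We call $\Omega$ *loose* if $\langle a,n_j\rangle f\ge0$ in $\Omega$ for every letter $j$ which it touches. In that case the function $f_\Omega=f\,1_\Omega$ satisfies
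$$Q_V(f_\Omega)=\int_{\Omega\cap\partial D}f\,\partial_\nu f\le0.$$
This has two consequences.

**(A)** *If $f$ changes sign, then every loose domain touches every letter.* Otherwise choose $0\neq e\in\mathbb R^r$ orthogonal to $n_j$ for all letters $j$ touched by $\Omega$. Then $f_\Omega e\in H_\ell$ and $Q_V(f_\Omega e)\le0$. By admissibility, $f_\Omega e$ solves the equation on $S$. It vanishes on an open set, contradicting unique continuation.

**(B)** *If $f$ has at least three nodal domains, then at most one is loose.* Otherwise a nontrivial combination of two functions $f_\Omega$ lies in $H_V$ and has $Q_V\le0$. It belongs to $\mathcal N_0$ and vanishes on a third domain, which is again impossible.

Suppose that (1) fails at a point $x$. Then at least four sectors of alternating sign meet at $x$. Let $\Omega_1,\dots,\Omega_4$ be the nodal domains containing four consecutive ones. If (2) fails, let $\Omega_1,\dots,\Omega_4$ instead be the domains containing the four given points.

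These domains are distinct. Indeed, suppose $\Omega_1=\Omega_3$. In the first case, a loop through $x$ in $\Omega_1\cup\{x\}$ encloses a domain of the opposite sign which touches no letter. In the second case, an arc in $\Omega_1$ cuts off such a domain touching only $b$. Either domain is loose, contradicting (A). Likewise $\Omega_2\ne\Omega_4$.

Let $J^\pm=\{j:\pm\langle a,n_j\rangle>0\}$. If $J^-$ were empty, all positive domains would be loose, contradicting (B). Thus $J^-\ne\emptyset$, and similarly $J^+\neq\emptyset$. Every positive domain touches a letter in $J^-$: by definition if it is not loose, and by (A) if it is. Similarly, every negative domain touches a letter in $J^+$.

Join $x$, respectively the four given points, to such sides by arcs in the domains $\Omega_i$. By planarity, $w(\ell)$ has a cyclic subsequence of four letters lying alternately in $J^-$ and $J^+$. These sets are disjoint and do not contain $b$, so one of them has a single element. This contradicts the assumption that $w(\ell)$ is unmixed, and proves (1) and (2).

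In (3), all nodal domains are loose and $f$ changes sign. By (A) and (B) there are exactly two domains, and both touch the two letters $j,k\ne b$. Each thus contains a crosscut from a $j$-side to a $k$-side.

Let $x$ be a vertex between $j$ and $k$. Going around $\partial D$ from $x$ in the appropriate direction, we meet all $j$-sides before all $k$-sides. Since the two crosscuts are disjoint, one of them separates $x$ from the other. So one nodal domain does not accumulate at $x$. By the strong maximum principle on $S$, we get $f(x)\ne0$. ∎

**Proposition 3.2.** *Suppose that $w(\ell)$ has length at least four. Let $\psi_1,\dots,\psi_N\in\mathcal N_0$ be such that $U=(u,\psi_1,\dots,\psi_N)$ is weakly conformal and $|U|=1$. Then, after an isometry of the last coordinates, $U$ is a $G$-equivariant minimal embedding of $S$ into $\mathbb S^3$, and $U(S)\cap T=U(\overline D)$.*

*Proof.* **Step 1: $U$ is a minimal immersion into $\mathbb S^3$.** From $-\Delta U=VU$ and $|U|=1$ we get $V=|\nabla U|^2$. So $U$ is harmonic, and hence real analytic on $S$.

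Each function $\langle u,n_j\rangle$ is odd under $s_j$ and vanishes exactly on the fixed set of $s_j$. By Hopf's lemma its gradient is nonzero there. By Lemma 3.1 (1), $\nabla U$ does not vanish in $D$ either. Being conformal, $U$ is a minimal immersion.

By Lemma 3.1 (1), the linear map $(a,\psi)\mapsto(f(x),\nabla f(x))\in\mathbb R^3$ is injective for $x\in D$. Hence $r-1+\dim\mathcal N_0\le3$. We may thus assume $U=u$ if $r=4$, and $U=(u,\psi)$ if $r=3$.

In the latter case $\psi\ne0$. Otherwise $U$ would map $\overline D$ into a spherical triangle, and each side would run with nonzero speed along an edge from one corner to another. The two neighbours of every side would then have different letters. The only unmixed words with this property have length three.

**Step 2: Projection to the base face.** Let $Y$ be the orthogonal projection of $U$ to $n_b^\perp\cong\mathbb R^3$. By Lemma 3.1 (1), we can orient $n_b^\perp$ so that
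$$\det(Y,\partial_1Y,\partial_2Y)>0\quad\text{in }D.\tag{3.1}$$
For $j\ne b$, put $\kappa_j=-\langle n_j,n_b\rangle\ge0$ and $\hat n_j=n_j+\kappa_jn_b\in n_b^\perp$. Then $\langle\hat n_j,\hat n_k\rangle\le0$ for $j\neq k$. The face $F=F_b$ is the subset of the unit sphere of $n_b^\perp$ on which all $\langle\cdot,\hat n_j\rangle\ge0$. It is a triangle if $r=4$ and a lune if $r=3$, with angles at most $\pi/2$.

Let $E_j=F\cap\hat n_j^\perp$ be the edges of $F$. Normalised orthogonal projection along $\hat n_j$ defines a map $\pi_j\colon F\setminus\mathbb R\hat n_j\to E_j$. On $\overline D$ we have
$$\langle Y,\hat n_j\rangle=\langle U,n_j\rangle+\kappa_j\langle U,n_b\rangle\ge0.\tag{3.2}$$

We claim that $Y(x)\notin\mathbb R\hat n_j$ for $x$ in a closed $j$-side. If $Y(x)=t\hat n_j$, then $t\ge0$ by (3.2). For $k\ne j,b$ it follows that
$$0\le\langle U(x),n_k\rangle\le t\langle\hat n_j,\hat n_k\rangle\le0,$$
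so $x$ also lies in a closed $k$-side. This is impossible for $r=4$, since a point lies in at most two closed sides. For $r=3$ we would also have $\psi(x)=0$, contradicting Lemma 3.1 (3).

Since $Y=U$ on the $b$-sides, $Y$ never vanishes. Thus $y=Y/|Y|$ maps $\overline D$ continuously to $F$, and it is an orientation-preserving local diffeomorphism in $D$.

Let $\tau$ be the positive tangent of $\partial D$. On a $j$-side, (2.3) and (3.1) give $\det(Y,-\hat n_j,\partial_\tau Y)\ge0$. This means that
$$\pi_j\circ y\text{ moves weakly monotonically along }E_j\text{, in the positive direction of }\partial F.\tag{3.3}$$

**Step 3: The base sides.** Let $\sigma$ be the restriction of $y=U$ to a closed $b$-side. It is a regular analytic curve in the interior of $F$, except for its endpoints, which are interior points of edges. At a vertex between $b$ and $j$, equivariance shows that the tangent plane of $U$ is spanned by $n_b$ and $n_j$. Hence $\sigma$ meets $\partial F$ orthogonally.

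Take conformal coordinates in which the side is $\{x_2=0\}$ and $D$ is $\{x_2>0\}$. Along the side, $\partial_2Y=0$ and $\partial_2^2Y=-\partial_1^2Y-VY$. So (3.1) implies $\det(Y,\partial_1Y,\partial_1^2Y)\le0$, which says that $\sigma$ bends weakly to the right. It does not lie in a great circle. Otherwise a nonzero linear function of $Y$ would have zero Cauchy data and vanish identically, contrary to (3.1).

The curve $\sigma$ is simple. Suppose it passes twice through a point $z$. A generic great circle through $z$ and a further point of $\sigma$ crosses $\sigma$ transversally at these three parameter values. If $z\in\partial F$, both branches leave $z$ in the same direction, and we shift the circle slightly in that direction. In either case a linear function of $Y$ changes sign three times along the side, contradicting Lemma 3.1 (2).

Let $K_\sigma\subset F$ be the closed disc to the right of $\sigma$. Its oriented boundary is $A_\sigma-\sigma$, where $A_\sigma$ is the positively oriented arc of $\partial F$ from the initial point $z_1\in E_j$ of $\sigma$ to the terminal point $z_2\in E_k$. This boundary is locally convex, so $K_\sigma$ is convex. We claim that
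$$A_\sigma\text{ contains no corner of }F\text{ if }j=k,\text{ and exactly one corner if }j\neq k.\tag{3.4}$$

If $j=k$ and the claim fails, then $K_\sigma$ contains all the other edges and an interior point of $E_j$. Convexity gives $K_\sigma=F$, which is absurd. If $j\ne k$ and $r=3$, there is nothing to prove.

Let $j\neq k$ and $r=4$. We must show that the corner $\xi=E_j\cap E_k$ lies in $K_\sigma$. Suppose it does not. The great circle perpendicular to $E_j$ at $z_1$ is tangent to $\sigma$, so it supports $K_\sigma$, with $\xi$ on the other side. The edges of $F$ have length at most $\pi/2$, and therefore
$$\operatorname{dist}(\xi,z_1)\le\operatorname{dist}(\xi,\pi_j(z_2))<\operatorname{dist}(\xi,z_2).$$
Exchanging the roles of $z_1$ and $z_2$ gives a contradiction. This proves (3.4).

**Step 4: $y$ is injective in $D$.** Let $\Gamma=y|_{\partial D}$, and let $\Gamma'$ be obtained from $\Gamma$ by replacing every $\sigma$ with $A_\sigma$. For almost every $z\in F$, the winding numbers in the disc $F$ satisfy
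$$\#\big(y^{-1}(z)\cap D\big)=\operatorname{wind}(\Gamma,z)=\operatorname{wind}(\Gamma',z)-\sum_\sigma1_{K_\sigma}(z)\le\operatorname{wind}(\Gamma',z).\tag{3.5}$$
Since $w(\ell)$ is unmixed and (3.4) holds, $\Gamma'$ is a concatenation of $r-1$ arcs $\Gamma_j$, one for each $j\ne b$. The arc $\Gamma_j$ consists of images of $j$-sides and of positively oriented parts of $E_j$. By (3.3), $\pi_j\circ\Gamma_j$ is weakly monotone.

For almost every $z\in F$ there is a letter $j\ne b$ such that
$$\kappa_k\langle z,\hat n_j\rangle<\kappa_j\langle z,\hat n_k\rangle\quad\text{for all }k\ne j,b\text{ with }\kappa_k>0.\tag{3.6}$$
Indeed, it suffices to maximise $\kappa_j/\langle z,\hat n_j\rangle$. Let $L$ be the geodesic segment obtained by normalising $z-s\hat n_j$, from $s=0$ until just after it leaves $F$ through $E_j$.

As $s$ grows, the product of $z-s\hat n_j$ with $\hat n_j$ decreases, while its product with any other $\hat n_k$ does not. So $L$ misses the edges $E_k$ with $k\ne j$, and (3.6) persists along $L$. On the other hand, (3.2) shows that on a $k$-side
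$$\kappa_k\langle y,\hat n_j\rangle\ge\kappa_j\langle y,\hat n_k\rangle,$$
and that $y\in E_k$ there if $\kappa_k=0$. Hence $L$ misses $\Gamma_k$ for all $k\ne j$.

Finally, $\pi_j$ is constant on $L$, and the monotone map $\pi_j\circ\Gamma_j$ takes all but countably many values at most once. So for almost every $z$, the curve $\Gamma'$ meets $L$ at no more than one parameter value, and $\operatorname{wind}(\Gamma',z)\le1$. Since $y|_D$ is an open map, (3.5) implies that it is injective.

**Step 5: $U$ is an embedding.** The map $U$ sends $D$ into the interior of $T$. By Step 4 and equivariance, it is injective on $\bigcup_{g\in G}gD$, which is the preimage of the complement of the mirrors.

Suppose that $U(x)=U(x')$ with $x\ne x'$. Disjoint neighbourhoods of $x$ and $x'$ are mapped to two minimal discs with a common point. By the maximum principle, their intersection contains an arc. This arc lies in the union of the mirrors, so a subarc lies in a single mirror.

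Both discs meet that mirror orthogonally, so they are tangent along the subarc and coincide near it by unique continuation. They then share points outside the mirrors, a contradiction. The identity $U(S)\cap T=U(\overline D)$ holds because every orbit meets $T$ once. ∎

## 4 Construction of the multi-parameter families

From now on $w$ is an unmixed word with base $b$ and length $p$. Up to Möbius transformations, the labellings with word $w$ depend on $p-3$ parameters. We enlarge this family by allowing sides to collapse.

**Definition 4.1.** The *width* of $w$ is
$$W(w)=\sup\{\Lambda(\ell):\ \ell\text{ is full and }w(\ell)\preceq w\}.$$

For the pentagon $(1,2,1,3,4)$ this is a two-parameter family. The full words on its boundary are the quadrilaterals $(2,1,3,4)$ and $(1,2,3,4)$.

**Lemma 4.2.** $W(w)\le2\mathscr H^2(F_b)$.

*Proof.* Let $\ell$ be full with $w(\ell)\preceq w$, and let $V$ be admissible. Divide $\partial D$ into $r-1$ arcs, one for each $j\neq b$, such that the $j$-th arc contains all $j$-sides. There is a conformal or anticonformal map $\Psi$ of $D$ onto $F_b$ sending the $j$-th arc to $F_b\cap F_j$. Its component in $\mathbb R^r$ belongs to $H_\ell$.

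If $r=3$, such maps form a one-parameter family. At its two ends they converge pointwise in $D$ to the two corners $(0,0,0,\pm1)$ of the lune. By continuity we can choose $\Psi$ with fourth component in $H_V$. In both ranks we obtain
$$\int_DV=\int_DV|\Psi|^2\le\int_D|\nabla\Psi|^2=2\mathscr H^2(F_b).\qquad∎$$

**Proposition 4.3.** *There is a full labelling $\ell$ with $w(\ell)\preceq w$ and $\Lambda(\ell)=W(w)$.*

*Proof.* Write $W=W(w)>0$. Choose full labellings $\ell_i$ with $w(\ell_i)\preceq w$ and admissible densities $V_i$ with $\int V_i\to W$. By Szegő's lemma [Sze], we may apply Möbius transformations so that each $V_i$ has its centre of mass at the origin.

Pass to a subsequence along which the words are constant, the vertices converge, and $V_i\,dx$ converges weakly to a measure $\mu$ on $\overline D$. Let $Z$ be the finite set of limits of vertices. Discarding collapsed sides and merging neighbours with equal letters gives a labelling $\ell$ with $w(\ell)\preceq w$.

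The measure $\mu$ has no atom on $\partial D$. Indeed, an atom there has mass $\mu_0\le W/2$, because the centre of mass is the origin. Inequality (2.1) passes to the limit for Lipschitz functions. Applying it to logarithmic cutoff functions which concentrate at the atom gives $\mu_0(W-\mu_0)\le0$, so $\mu_0=0$.

Given $\delta>0$, there is a Lipschitz function $0\le\chi\le1$ which vanishes near $Z$, equals $1$ at distance at least $\delta$ from $Z$, and satisfies
$$\|v\nabla\chi\|_{L^2}\le\delta\|v\|_{H^1}\quad\text{for all }v\in H^1(D).$$
To construct it, let $\rho$ be the distance from $Z$, and let $\chi$ be a slowly varying function of $\log\log(1/\rho)$. The bound then follows from Hardy's inequality
$$\int_{\{\rho<1/2\}}\frac{v^2}{\rho^2\log^2\rho}\le C\|v\|_{H^1}^2.$$

For all large $i$, multiplication by $\chi$ maps $H_\ell$ into $H_{\ell_i}$. Hence
$$\int_D\chi^2V_i|v|^2\le\big(\|\nabla v\|_{L^2}+\delta\|v\|_{H^1}\big)^2\quad\text{for all }v\in H_\ell.\tag{4.1}$$
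Since $\mu(Z)=0$, we have $\int\chi^2d\mu\to W$ as $\delta\to0$. If $\ell$ were not full, $H_\ell$ would contain a nonzero constant, and (4.1) would give $W=0$.

So $\ell$ is full. By the Poincaré inequality, (4.1) and (2.1), the density $(1+C\delta)^{-2}\chi^2V_i$ is admissible for $\ell$, where $C$ depends only on $\ell$. Letting $i\to\infty$ and then $\delta\to0$ gives $\Lambda(\ell)\ge W$. ∎

## 5 Strict width estimates and topological control

Let $\ell$ be any full labelling with $w(\ell)\preceq w$ and $\Lambda(\ell)=W(w)$. By Corollary 2.4, there is a regular admissible density $V$ with $\int_DV=W(w)$. We write $Q=Q_V$.

The null space of $Q$ on $H_\ell\oplus H_V$ is
$$\mathcal N=\bigoplus_\alpha\mathcal N_\alpha\oplus\mathcal N_0,$$
where $\mathcal N_\alpha=\mathbb Ru_\alpha$ if $\lambda_\alpha=1$, and $\mathcal N_\alpha=0$ otherwise. For a letter $k$, let $\mathcal N^k$ be the same sum without the term $\mathcal N_\alpha$ for which $n_k\in R_\alpha$.

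A *variation* consists of a trace-free symmetric matrix field $h$ and a function $\varphi$ with $\int_D\varphi V=0$, both smooth and compactly supported in $D$. It defines the quadratic form
$$B(v)=\int_D\langle h\nabla v,\nabla v\rangle-\varphi V|v|^2,$$
summed over the components of $v$.

We say that the letter $k$ *can be inserted* at $x\in\partial D$ if two conditions hold. First, $x$ lies in no closed $k$-side. Second, $x$ is an endpoint of arbitrarily short arcs $I$ within one side such that relabelling $I$ by $k$ yields a subword of $w$.

**Lemma 5.1.**

1. *No variation makes $B$ positive definite on $\mathcal N$.*
2. *If $k$ can be inserted at some point, then no variation makes $B$ positive definite on $\mathcal N^k$.*

*Proof.* Suppose that such a variation exists. We treat both cases together.

In case (2), let $I_\varepsilon$ be the arc of length $\varepsilon$ ending at the point of insertion, and let $\ell_\varepsilon$ be obtained by relabelling it. Put $\mathcal N'=\mathcal N^k$, and let $\alpha$ be the index with $n_k\in R_\alpha$. We may assume $\mathcal N_\alpha\neq0$, since otherwise we are in case (1). In case (1), put $I_\varepsilon=\emptyset$, $\ell_\varepsilon=\ell$ and $\mathcal N'=\mathcal N$.

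Let $\mathcal H_\varepsilon$ be defined like $H_\ell\oplus H_V$, but with no boundary condition on $I_\varepsilon$. It contains both $\mathcal N$ and $H_{\ell_\varepsilon}\oplus H_V$. All unmarked norms below are $H^1$-norms, and the constants $\gamma,\beta,C>0$ do not depend on $\varepsilon$.

For small $\varepsilon$ we have
$$Q(v_1)\ge\gamma\|v_1\|^2\quad\text{for all }v_1\in\mathcal H_\varepsilon\text{ orthogonal to }\mathcal N.\tag{5.1}$$
Otherwise there are such unit vectors, with $\varepsilon\to0$, along which $\limsup Q\le0$. A weak limit lies in $H_\ell\oplus H_V$, is orthogonal to $\mathcal N$, and has $Q\le0$, so it is zero. By compactness of the Sobolev embedding, $Q$ then tends to $1$ along the sequence, a contradiction.

Now let $v\in H_{\ell_\varepsilon}\oplus H_V$. Write $v=v_0+v_1$, with $v_0\in\mathcal N$ and $v_1$ orthogonal to $\mathcal N$. Decompose further $v_0=v'+tu_\alpha$ with $v'\in\mathcal N'$, where $t=0$ in case (1).

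Elements of $\mathcal N$ are smooth on $S$. So near a vertex between $i$ and $j$, their gradients in $D$ grow at most like the distance to the power $-1+1/m_{ij}$. In particular their normal derivatives lie in $L^q(\partial D)$ for some $q>1$. The trace operator maps $H^1(D)$ into $L^{s}(\partial D)$ for every finite $s$. Green's formula and Hölder's inequality therefore give
$$|Q(v_0,v_1)|=\Big|\int_{I_\varepsilon}\langle\partial_\nu v_0,v_1\rangle\Big|\le C\varepsilon^\beta\|v_0\|\,\|v_1\|.\tag{5.2}$$

On $I_\varepsilon$ we have $0=\langle v,n_k\rangle=t\langle u_\alpha,n_k\rangle+\langle v_1,n_k\rangle$. By Lemma 2.2, $\langle u_\alpha,n_k\rangle$ is bounded below by a positive constant near the point of insertion. The trace inequality with $s=4/\beta$ yields
$$t^2\le C\varepsilon^{-\beta/2}\|v_1\|^2.\tag{5.3}$$

Set $\eta=\varepsilon^\beta$. The form $B$ is bounded and splits over the summands of $\mathcal N$. After decreasing $\gamma$, we thus have $B(v_0)\ge\gamma\|v'\|^2-Ct^2$. Together with (5.1) and (5.2), this gives
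$$(Q+\eta B)(v)\ge(\gamma-C\eta)\|v_1\|^2-C\eta\|v_0\|\,\|v_1\|+\gamma\eta\|v'\|^2-C\eta t^2.$$
We bound the second term by $\frac\gamma4\|v_1\|^2+C\eta^2(\|v'\|^2+t^2)$ and use (5.3). For a fixed small $\varepsilon$ we obtain
$$(Q+\eta B)(v)\ge\tfrac\gamma2\|v_1\|^2+\tfrac{\gamma\eta}2\|v'\|^2\ge\delta\|v\|^2,$$
with $\delta>0$ independent of $v$.

Equip $\overline D$ with the metric whose inverse is $\mathrm{Id}+\eta h$. Since $\det(\mathrm{Id}+\eta h)\le1$, its Dirichlet integral is at least $\int\langle(\mathrm{Id}+\eta h)\nabla v,\nabla v\rangle$. For small $\delta'>0$, this integral therefore dominates $\int V'|v|^2$ on $H_{\ell_\varepsilon}\oplus H_V$, where
$$V'=(1+\delta')(1+\eta\varphi)V.$$

Recall that $H_V$ is a complement of the constants. Uniformising the new metric, we obtain a full labelling with word $w(\ell_\varepsilon)\preceq w$ and an admissible density of mass $(1+\delta')W(w)$. This contradicts the definition of $W(w)$. ∎

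The next proof begins with the separation argument commonly used for extremal metrics [Nad, FS].

**Proposition 5.2.** *We have $\lambda_\alpha=1$ for all $\alpha$, and there is a weakly conformal map $U=(u,\psi_1,\dots,\psi_N)$ with $|U|=1$, where $u$ is as in (2.2) and $\psi_i\in\mathcal N_0$. Moreover, $w(\ell)=w$.*

*Proof.* Let $\mathcal N'$ be $\mathcal N$ or one of the spaces $\mathcal N^k$, and suppose that no $B$ is positive definite on $\mathcal N'$. The restrictions of the forms $B$ make up a linear space which misses the open cone of positive definite forms. By the separation theorem, there are $v_1,\dots,v_N\in\mathcal N'$, not all zero, with $\sum_iB(v_i)=0$ for every variation.

Each $\mathcal N_\alpha$ has dimension at most one. So we can collect the components of the $v_i$ into a nonzero map
$$U=\Big(\sum_\alpha t_\alpha u_\alpha,\ \psi_1,\dots,\psi_N\Big)$$
with $B(U)=0$ for every variation. Here $t_\alpha\ge0$, and $t_\alpha=0$ unless $u_\alpha\in\mathcal N'$. Varying $h$ shows that $U$ is weakly conformal. Varying $\varphi$ shows that $|U|$ is constant, and we normalise it to be $1$. Then $V=|\nabla U|^2$.

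If $t_\alpha=0$ and $n_j\in R_\alpha$, then $\partial_\nu U=0$ on the $j$-sides. By conformality $V$ vanishes along these sides, which contradicts its regularity. Hence all $t_\alpha$ are positive.

By Lemma 5.1 (1), this reasoning applies to $\mathcal N'=\mathcal N$ and proves the first assertion. For $\mathcal N'=\mathcal N^k$ its conclusion is false. So for every letter $k$, some $B$ is positive definite on $\mathcal N^k$. By Lemma 5.1 (2), no letter can be inserted anywhere.

Suppose that $w(\ell)$ is a proper subword of $w$. Then two consecutive letters $i,j$ of $w(\ell)$ are separated in $w$ by a nonempty string. If this string contains a letter $k\ne i,j$, then $k$ can be inserted at the vertex between the two sides. Otherwise the string begins with $j,i$, and $j$ can be inserted at an interior point of the $i$-side. Both are impossible, so $w(\ell)=w$. ∎

**Corollary 5.3.** *If $w'$ is a proper full subword of $w$, then $W(w')<W(w)$. Moreover, $W(w)<2\mathscr H^2(F_b)$.*

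*Proof.* By definition $W(w')\le W(w)$. In the case of equality, a labelling attaining $W(w')$ would also attain $W(w)$, contradicting Proposition 5.2.

Replacing one letter $j\ne b$ of $w$ by $j,b,j$ gives a longer unmixed word $w^+$ with the same base. By Lemma 4.2, $W(w)<W(w^+)\le2\mathscr H^2(F_b)$. ∎

*Proof of Theorem 1.1.* By Proposition 4.3 and Corollary 2.4, the width $W(w)$ is attained by a labelling $\ell$ and a regular density $V$. Proposition 5.2 shows that $w(\ell)=w$ and provides a map $U$ to which Proposition 3.2 applies. Thus $\Sigma_w=U(S_\ell)$ is a closed, connected, embedded, $G$-invariant minimal surface in $\mathbb S^3$, and $\Sigma_w\cap T=U(\overline D)$ is a polygon with word $w$.

The surface is tiled by $|G|$ polygons, with $p|G|/2$ edges and $\sum_i|G|/(2m_{w_iw_{i+1}})$ vertices. Euler's formula gives the genus, which proves (1).

The induced metric is $\frac12V|dx|^2$, so the area of $\Sigma_w$ equals $\frac12|G|\,W(w)$. Hence (2) follows from Corollary 5.3.

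Finally, $\lambda_1(S_\ell,V)\ge1$ by Lemma 2.2, and the components of $U$ are eigenfunctions with eigenvalue $1$. In the induced metric this is statement (3). ∎

*Proof of Corollary 1.2.* A type of pentagon is a full word of length five, up to reversal [BHS, Section 1]. There is none in rank at most two. Up to renaming the letters, the only such word is $(1,2,1,2,3)$ in rank three and $(1,2,1,3,4)$ in rank four. Both are unmixed with base $2$, so Theorem 1.1 applies.

The resulting surfaces have positive genus. Their umbilics are therefore zeros of a nontrivial holomorphic Hopf differential, as required in the definition of a reflection surface in [BHS]. ∎
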